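\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\dot H^1}
\newcommand{\hr}{\dot H^1_{rad}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cH}{\mathcal H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Soliton resolution for generic energy-critical INLS]{Soliton resolution for generic focusing energy-critical inhomogeneous NLS}
\author{Claude}
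\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial solutions in three dimensions of
$$iu_t+\Delta u+|x|^{-b}|u|^{p-1}u+|x|^{-2}h(\log|x|,|x||u|^2)u=0,$$
where $0\le b<\frac43$, $p=5-2b$, and $h$ is small and supported in an arbitrarily thin layer $1\le|x||u|^2\le1+d$. For $h$ in a dense $G_\delta$ set we prove soliton resolution at all energies. Every radial solution bounded in $\h$, global or not, decomposes into decoupled ground states and radiation, continuously in time and in the energy norm. For the quintic NLS ($b=0$) the perturbation is generic in $C^\infty$. The proof shows that a generic layer forces every solution crossing it to radiate, and that below the layer a third order virial functional is monotone.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the asymptotic behavior of large radial solutions to the Cauchy problem
\begin{equation}\label{main}
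\left\{\begin{array}{l}
iu_t+\Delta u+|x|^{-b}|u|^{p-1}u+|x|^{-2}h(\log|x|,|x||u|^2)u=0\quad\text{in }\R^{1+3},\\
u(0)=\varphi\in\hr(\R^3),
\end{array}\right.
\end{equation}
where $0\le b<\frac43$, $p=5-2b$, and $h$ is a small real function. For $h=0$ this is the focusing energy-critical inhomogeneous NLS, and for $h=0$, $b=0$ it is the quintic NLS. We normalize $\|u\|_{\h}^2=\frac1{4\pi}\int|\nabla u|^2dx$ and put
$$\sigma=2-b,\qquad r=|x|=e^s,\qquad q=r|u|^2,\qquad f(s,q)=q^\sigma+h(s,q).$$
We call $q$ the {\it amplitude}. The nonlinearity is $r^{-2}f(s,q)u$, and \eqref{main} is Hamiltonian with energy
$$E_h(u)=\frac12\int\big(|\nabla u|^2-r^{-3}\mathcal F(s,q)\big)dx,\qquad \mathcal F(s,q)=\int_0^qf(s,q')\,dq'.$$
The scaling $u\mapsto\lambda^{\frac12}u(\lambda^2t,\lambda x)$ only translates $h$ in $s$. So \eqref{main} is essentially energy-critical in the sense of Cho, Hong, and Lee \cite{chl}, whose equation corresponds to $f=|x|^bg(x)q^\sigma$.

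By a solution on an interval $I$ we mean $u\in C(I;\hr)$ satisfying \eqref{main} with $|x|^{-1}\nabla u\in L^2_{loc}(I;L^2_x)$. Each $\varphi$ generates a unique maximal solution (Proposition \ref{lwp}), whose forward lifespan is denoted by $[0,T_+)$. The ground state is
$$Q_b(x)=\Big(1+\frac{|x|^\sigma}{\sigma+1}\Big)^{-\frac1\sigma},\qquad \Delta Q_b+|x|^{-b}Q_b^p=0.$$

For $h=0$ the dynamics is understood up to the energy of $Q_b$ and slightly beyond. Radial scattering below the ground state is due to Kenig and Merle \cite{km} for $b=0$ and to \cite{chl} for $0<b<\frac43$. For larger $b$ and non-radial data see \cite{cl,gm,park,sz}. Threshold solutions are classified in \cite{dm,lyz,cfm}, and Nakanishi and Roy \cite{nr} treat energies slightly above the threshold. Bounded solutions with one concentrating bubble are constructed in \cite{op,sch,kim}.

The soliton resolution conjecture predicts that every bounded radial solution, however large, becomes a sum of decoupled ground states and radiation. For the energy-critical wave equation this is a theorem of Duyckaerts, Kenig, and Merle \cite{dkm} and of Jendrej and Lawrie \cite{jl}. For the energy-critical NLS it is open (see \cite{jlx}), and without symmetry a resolution with fixed profiles can fail \cite{ch}. For subcritical equations, Tao \cite{tao1,tao2} and Liu and Soffer \cite{ls} separate the radiation from a weakly localized part, but do not show that this part consists of solitons.

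Following a point of view advocated by Komech (see \cite{kk}), we ask whether resolution holds for generic equations. Fix $0<d\le1$, as small as one wishes, and an order of smoothness $k$ such that
\begin{equation}\label{k-con}
1\le k\le p-\tfrac43,\qquad\text{or}\qquad b\in\{0,1\}\ \text{ and }\ 1\le k\le\infty.
\end{equation}
The value $k=1$ is always allowed. Let $X^k$ be the space of real functions $h(s,q)$ which vanish for $q\notin(1,1+d)$ and whose derivatives of order at most $k$ are bounded and uniformly continuous. It is a Banach space, or a Fr\'echet space if $k=\infty$. Let
$$\cU=\big\{h\in X^k:\ \|h\|_{C^1}:=\sup\max(|h|,|h_s|,|h_q|)<\tfrac1{50}\big\}.$$
The maximal amplitude of $Q_b$ is $(\frac{\sigma+1}4)^{1/\sigma}<1$. Hence all rescalings of $Q_b$ solve \eqref{main} for every $h\in\cU$.

Our main result is the following.

\begin{thm}\label{mainthm}
Let $0\le b<\frac43$ and assume \eqref{k-con}. For each $M>0$ there is an open dense subset $\mathcal O_M$ of $\cU$ with the following property. Let $h\in\mathcal O_M$ and let $u$ be a maximal solution of \eqref{main} with $\sup_{0\le t<T_+}\|u(t)\|_{\h}\le M$. Then there exist an integer $J\ge0$, $\varphi_+\in\hr$, phases $\theta_j(t)$, and scales $\lambda_j(t)>0$ such that
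\begin{equation}\label{resol}
\lim_{t\to T_+}\Big\|u(t)-u_{rad}(t)-\sum_{j=1}^J\frac{e^{i\theta_j(t)}}{\lambda_j(t)^{1/2}}Q_b\Big(\frac{\cdot}{\lambda_j(t)}\Big)\Big\|_{\h}=0,
\end{equation}
and one of the following holds.
\begin{enumerate}
\item[$(1)$] $T_+=\infty$, $u_{rad}(t)=e^{it\Delta}\varphi_+$, and $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll\sqrt t$.
\item[$(2)$] $T_+<\infty$, $u_{rad}(t)=\varphi_+$, $J\ge1$, and $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll\sqrt{T_+-t}$.
\end{enumerate}
In particular, for $h$ in the dense $G_\delta$ set $\bigcap_{M\in\mathbb N}\mathcal O_M$, this holds for every solution bounded in $\h$.
\end{thm}

Here $\lambda\ll\lambda'$ means $\lambda/\lambda'\to0$. Thus the radial conjecture, in its usual form and with its usual bubbles, holds after an arbitrarily small change of the nonlinearity. No condition on energy, mass, regularity, or decay is imposed. The theorem does not decide the case $h=0$ itself, and it says nothing about unbounded solutions.

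The proof has three parts.

(1) {\it A virial estimate below the layer} (Section \ref{sec-vir}). For waves the virial identity controls $u_t$, which is a basic ingredient of \cite{jl}. The usual Schr\"odinger virial identity does not. We use instead a third order functional in the variable $s$, modeled on the conserved quantity that follows the energy in the hierarchy of Zakharov and Shabat \cite{zs}. It is corrected so as to be bounded on $\h$.

(2) {\it Profile decomposition at all times} (Section \ref{sec-prof}). The virial estimate implies that $u_t$ scatters. Then $u(t)-u_{rad}(t)$ is a Palais--Smale sequence along every sequence of times, and no analysis of collisions is needed.

(3) {\it Rigidity in the layer} (Sections \ref{sec-non} and \ref{sec-rig}). If $u$ keeps entering the layer, a rescaled limit does so without emitting radiation. We exclude this by placing narrow oscillating spikes in $h$. The idea that a nonlinearity turns bound oscillations into radiation goes back to \cite{sig,sw,kk}. Here the perturbation makes the radiation detectable without any knowledge of the solution.

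\medskip
\noindent\textbf{Notations.}

\noindent$\bullet$ We write $v=ru$ and $w=r^{1/2}u$, so that $q=|w|^2$. We regard $w$ as a function of $s$. Unless marked otherwise, $L^a$ and $H^a$ refer to $s\in\R$, and $\la w,w'\ra=\re\int\bar ww'\,ds$.

\noindent$\bullet$ We set $D=-i\partial_s$, $A=D^2+\frac14$, and $F(w)=|w|^{2\sigma}w$. Then $\|u\|_{\h}^2=\la Aw,w\ra=\int_0^\infty|v_r|^2dr$. The real differential $F'=F'(w)$ is symmetric. We put
$$\cE(w)=Aw-F(w),\qquad Y=r^{-1}\cE(w).$$

\noindent$\bullet$ Throughout, $h\in\cU$ and $\|u(t)\|_{\h}\le M$. Constants in $\les$ may depend on $b$ and $M$, but not on $h$ unless stated.

\section{Local theory}

Equation \eqref{main} has the two equivalent forms
\begin{align}
iv_t+v_{rr}&=-\cN,& \cN&=r^{-2}f(s,q)v,\label{v-eq}\\
ir^2w_t&=\cE(w)-e,& e&=h(s,q)w.\label{w-eq}
\end{align}
We use the following smoothing estimates.

\begin{lem}[\cite{ky}]\label{kato}
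On $\R^n$, $n\ge3$, let $\|u\|_S=\|u\|_{L^\infty_tL^2_x}+\||x|^{-1}u\|_{L^2_{t,x}}$. Then
$$\|e^{it\Delta}\varphi\|_S\les\|\varphi\|_{L^2_x},\qquad\Big\|\int_0^te^{i(t-t')\Delta}G\,dt'\Big\|_S\les\||x|G\|_{L^2_{t,x}}.$$
\end{lem}

Let $Z(u)=\|r^{1/2}u_r\|_{L^2}$, which is a constant multiple of $\||x|^{-1}\nabla u\|_{L^2_x}$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{amp}
q(r)\le\int_0^r|v_r|^2dr\le M^2,\qquad\|u\|_{L^\infty}^2\les Z(u).
\end{equation}
Hence, for $a>2$,
\begin{equation}\label{power}
\|r^{-1}|w|^a\|_{L^2}^2\le\int r^{-2}\min(r\|u\|^2_{L^\infty},M^2)^a\,ds\les Z(u)^2.
\end{equation}
Both $F(w)$ and $e$, and their $s$-derivatives, are $O(q^\sigma(|w|+|w_s|))$. Moreover
\begin{equation}\label{ident}
r^{-1}w_s=r^{1/2}u_r+\tfrac12r^{-1}w,\qquad r^{-1}Aw=-(\partial_s+\tfrac32)(r^{1/2}u_r).
\end{equation}
Since $p>2$, it follows that
\begin{equation}\label{nonlin}
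\|r^{-1}F(w)\|_{H^1}+\|r^{-1}e\|_{H^1}+\|Y\|_{H^{-1}}\les Z(u).
\end{equation}

\subsection{Local well-posedness}

\begin{prop}\label{lwp}
Each $\varphi\in\hr$ generates a unique maximal solution. The existence time is uniform on compact sets of data.
\end{prop}

\begin{proof}
Given $\ve>0$, choose $r_0$ such that $e^{it\Delta}\varphi$ has amplitude at most $\ve^2$ for $r\le r_0$, $|t|\le1$. Choose $I\subset[-1,1]$ so short that $\|Z(e^{it\Delta}\varphi)\|_{L^2(I)}\le\ve$. Both choices are uniform on compact sets.

The radial functions with $u-e^{it\Delta}\varphi\in S$ and $\|\nabla(u-e^{it\Delta}\varphi)\|_S\le\ve$ form a complete space for the distance $\|u-u'\|_S$. They satisfy $q\les\ve^2$ for $r\le r_0$. Let $G(u)=r^{-2}fu$, so that $|x|G(u)\in L^\infty_tL^2_x$ by Hardy's inequality. Using \eqref{power} with $2<a<p$, we get
\begin{align*}
\||x|\nabla G(u)\|_{L^2_{t,x}}&\les\ve^{1+p-a}+r_0^{-1}|I|^{\frac12},\\
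\||x|(G(u)-G(u'))\|_{L^2_{t,x}}&\les(\ve^{p-1}+r_0^{-1}|I|^{\frac12})\|u-u'\|_S.
\end{align*}
By Lemma \ref{kato} the Duhamel map is a contraction if $\ve$ and then $|I|$ are small. The second estimate also gives uniqueness.
\end{proof}

\subsection{Regularization and weak solutions}

\begin{lem}\label{reg}
Let $I$ be a compact interval inside the lifespan of $u$, and let $w^\ve$ be the mollification of $w$ in time by a nonnegative kernel. Then $ir^2w^\ve_t=\cE(w^\ve)-e^\ve$, where $Y^\ve=r^{-1}\cE(w^\ve)\in L^2(I;L^2)$ and
$$w^\ve\to w\ \text{ in }C(I;H^1),\qquad r^{-1}e^\ve\to r^{-1}e\ \text{ in }L^2(I;H^1),\qquad Y^\ve\to Y\ \text{ in }L^2(I;H^{-1}).$$
\end{lem}

\begin{proof}
We have $e^\ve=(F(w)+e)^\ve-F(w^\ve)$. Since $|F(w^\ve)|\le(|w|^p)^\ve$, \eqref{power} and dominated convergence give $r^{-1}F(w^\ve)\to r^{-1}F(w)$ in $L^2(I;L^2)$. The identity
$$r^{-1}F(w)_s=F'(w)\,r^{1/2}u_r+\tfrac p2r^{-1}F(w)$$
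upgrades this to $L^2(I;H^1)$. With \eqref{ident} this proves the limits. Finally $u^\ve_t\in\h\cap\dot H^{-1}\subset L^2_x$, so that $Y^\ve=irw_t^\ve+r^{-1}e^\ve\in L^2(I;L^2)$.
\end{proof}

A {\it weak solution with bound $M$} is a continuous function $v$ with $v(t,0)=0$ and $\int|v_r|^2dr\le M^2$ which satisfies \eqref{v-eq} in distributions for $r>0$. By Hardy's inequality $v_t$ is bounded in $\dot H^{-1}(0,\infty)$. Mollifying the odd extension of $v$ in $r$ at scale $\ell$ changes it by $O(\ell^{1/2})$, and the result has time derivative $O(\ell^{-3/2})$. Therefore
\begin{equation}\label{holder}
|v(t,r)-v(t',r')|\les|t-t'|^{\frac14}+|r-r'|^{\frac12}.
\end{equation}

\section{Variational estimates}

Let $W=r^{1/2}Q_b$ and $\mathcal W=\{0\}\cup\{e^{i\theta}W(\cdot-s_0)\}$. If $w\in H^1$ solves $\cE(w)=0$, the first integrals $\im(\bar ww_s)$ and $|w_s|^2-\frac q4+\frac{q^{\sigma+1}}{\sigma+1}$ vanish. Hence $w\in\mathcal W$. The next lemma is a weighted quantitative form of this fact.

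\begin{lem}\label{dist}
If $Z(u)<\infty$, there is $W_*\in\mathcal W$ such that $y=r^{-1}(w-W_*)$ satisfies $\|y\|_{H^1}\les\|Y\|_{H^{-1}}$. In particular $r^{-1}\les\|Y\|_{H^{-1}}$ at every point where $q\ge1$.
\end{lem}

\begin{proof}
Since $u_r\in L^2(dr)$, the value $u(0)$ exists. Choose $W_*$ such that $r^{-1/2}W_*$ takes this value at the origin. As $\partial_rQ_b\in L^2(dr)$, Hardy's inequality gives $y\in H^1$. We have
\begin{equation}\label{y-eq}
(\partial_s+\tfrac12)(\partial_s+\tfrac32)y=-Y-r^{-1}(F(w)-F(W_*)).
\end{equation}
The last term is at most $a(s)|y|$, where $a=C(|w|^{2\sigma}+|W_*|^{2\sigma})$ is bounded in $L^2\cap L^\infty$. The inverse of the operator on the left has kernel $(e^{-s/2}-e^{-3s/2})1_{s>0}$. Thus $|y|\le y_0+y_1$, where
$$\|y_0\|_{L^2}\les\|Y\|_{H^{-1}},\qquad y_1(s)=\int_{-\infty}^se^{-\frac{s-s'}2}a|y|\,ds'.$$
Now $y_1'\le(a-\frac12)y_1+ay_0$ and $\int_{s'}^sa\les\sqrt{s-s'}$. Gronwall's inequality gives $y_1\les\int_{-\infty}^se^{-(s-s')/4}y_0\,ds'$. This bounds $\|y\|_{L^2}$, and then \eqref{y-eq} bounds $\|y\|_{H^1}$. The last assertion follows from $\max W<1$.
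\end{proof}

We also need the standard description of Palais--Smale sequences (compare \cite{str}).

\begin{lem}\label{ps}
If $y_n$ is bounded in $H^1$ and $\cE(y_n)\to0$ in $H^{-1}$, then along a subsequence $y_n=\sum_{j=1}^Je^{i\theta_j}W(\cdot-s_{j,n})+o(1)$ in $H^1$, with $s_{j+1,n}-s_{j,n}\to\infty$.
\end{lem}

\begin{proof}
If $y_n\to0$ uniformly, then $\la Ay_n,y_n\ra=\int|y_n|^{p+1}+o(1)\to0$. Otherwise suitable translates converge weakly to some $e^{i\theta}W$. Subtracting this profile leaves a sequence of the same kind and lowers $\la Ay_n,y_n\ra$ by $\la AW,W\ra+o(1)$. So the process stops after finitely many steps.
\end{proof}

\section{Virial estimate}\label{sec-vir}

For $q\le1$ we have $\frac\sigma2(q^{\sigma-\frac12}-q^{\frac12})^2\le\frac12$. This is clear if $\sigma\le1$, and for $1\le\sigma\le2$ the left side is at most $q(1-q)^2$. Fix $\ve_0>0$ such that
\begin{equation}\label{two-thirds}
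\tfrac\sigma2\,q\,(q^{\sigma-1}-1)^2\le\tfrac23\qquad\text{for }0<q\le1+\ve_0.
\end{equation}

\begin{prop}\label{virial}
Let $u$ be a solution on a compact interval $I$ with $q\le1+\ve_0$ for $r\le R$, where $0<R\le\infty$. Then
$$\int_I\|Y\|_{H^{-1}}^2dt\les1+R^{-2}|I|+\int_I\|r^{-1}e\|_{H^1}^2dt.$$
\end{prop}

\begin{proof}
We shall not use the form of $e$. By Lemma \ref{reg}, applied on interior subintervals, we may therefore assume that $w\in C^1(I;H^1)$ and $Y\in L^2(I;L^2)$.

{\it Step 1. The functional.} Let $K\ge2$ be a large constant, and put
$$\mu(x)=\int_0^x(1+y^2)^{-\frac34}dy,\qquad \fm(\xi)=\frac{\xi-K\mu(\xi/K)}{\xi^2},\qquad\fn(\xi)=K\mu(\xi/K)-\frac{\fm(\xi)}4.$$
The symbols $\fm,\fn$ are real on $\R$, and analytic and bounded for $|\im\xi|\le1$. In this strip, uniformly in $K$,
\begin{equation}\label{symbols}
|\fm|\les(K+|\xi|)^{-1},\qquad|\fm'|\les(K+|\xi|)^{-2},\qquad|1-\xi\fm|\les K(K+|\xi|)^{-1}.
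\end{equation}
We write $\fm,\fn$ also for $\fm(D),\fn(D)$, so that $\fm A=D-\fn$. With $F=F(w)$ define
$$\cL(w)=\frac12\la w,\fn Aw\ra-\la F,\fn w\ra+\frac1{p+1}\la F,Dw\ra-\frac12\la F,\fm F\ra.$$
This is a $C^1$ functional on $H^1$, and $|\cL(w)|\le C_K$.

Let $j=r^{-1}\im(\bar ww_s)$. From $F'z=q^\sigma z+2\sigma q^{\sigma-1}\re(\bar wz)w$ we find
$$F'Dw=q^\sigma Dw+2\sigma q^{\sigma-1}rjw,\qquad DF=pq^\sigma Dw-2\sigma q^{\sigma-1}rjw.$$
So the third term of $\cL$ has gradient $q^\sigma Dw$, and
$$\nabla\cL=\fn\cE+F'\fm\cE-2\sigma q^{\sigma-1}rjw.$$
Conjugation by $r$ replaces $D$ by $D-i$. Hence, with $z=\fm(D-i)Y$,
\begin{equation}\label{grad}
r^{-1}\nabla\cL=\fn(D-i)Y+F'z-2\sigma q^{\sigma-1}jw.
\end{equation}
Since $rw_t=-iY+ir^{-1}e$, we obtain $\frac d{dt}\cL=I_1+I_2+I_3+I_4$, where
\begin{align*}
I_1&=\int\im\fn(\xi+i)\,|\widehat Y|^2d\xi,&I_2&=\la F'z,-iY\ra,\\
I_3&=-2\sigma\int q^{\sigma-1}j\im(\bar wY)\,ds,&I_4&=\la r^{-1}\nabla\cL,ir^{-1}e\ra.
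\end{align*}
The Fourier transform in $s$ is taken unitary. Set
$$\|Y\|_*^2=\int(1+\xi^2/K^2)^{-\frac34}|\widehat Y|^2d\xi\ge\|Y\|^2_{H^{-1}}.$$
In Steps 2 and 3 the constants do not depend on $K$.

{\it Step 2. The terms $I_1$ and $I_2$.} We have $\im\fn(\xi+i)=\int_0^1\re\fn'(\xi+iy)\,dy=(1+O(K^{-1}))\mu'(\xi/K)$. Thus $I_1\ge(1-CK^{-1})\|Y\|_*^2$.

Write $Y=Y_0+(D-i)z$. By \eqref{symbols}, $\|Y_0\|_{L^2}\les\|Y\|_*$ and $\|z\|_{H^{1/4}}\les K^{-3/4}\|Y\|_*$. Since $F'$ is symmetric,
$$I_2=\la F'z,-iY_0-z\ra+\tfrac12\la(F')_sz,z\ra.$$
As $2\sigma>1$, we have $|(F')_s|\les|w_s|$. The embedding $H^{1/4}\subset L^4$ gives $|I_2|\les K^{-3/4}\|Y\|_*^2$.

{\it Step 3. The term $I_3$.} Take $W_*$ and $y$ from Lemma \ref{dist}. Let $a_*=\partial_sW_*/W_*$, or $a_*=0$ if $W_*=0$. This function is real, and it is bounded together with its derivative. Put
$$\eta=r^{-1}(w_s-a_*w)=y_s+(1-a_*)y.$$
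Then $j=\im(\bar w\eta)$, and Lemma \ref{dist} and \eqref{y-eq} give
\begin{equation}\label{eta}
\|\eta\|_{L^2}+\|\eta_s+Y\|_{L^2}\les\|Y\|_{H^{-1}},\qquad\|\eta\|_{L^2(r\ge R)}\les R^{-1}.
\end{equation}
In particular $j\in H^1$. From $j_s+j=-\im(\bar wY)$ we get
$$I_3=2\sigma\int j^2-2\int P[\eta,Y],\qquad P[z_1,z_2]=\sigma(q^{\sigma-1}-1)\im(\bar wz_1)\im(\bar wz_2).$$
The symmetric form $P$ is a locally Lipschitz function of $w$, so $\|P\|_{H^1}\les1$.

Split $Y=Y_1+X_s$, where $Y_1$ is the part of $Y$ with frequencies $|\xi|\le\sqrt K$. Then
$$\|Y_1\|_{L^2}^2\le(1+K^{-1})\|Y\|_*^2,\qquad\|X\|_{H^{1/4}}\les K^{-\frac38}\|Y\|_*.$$
For $r\le R$, \eqref{two-thirds} gives $2|P[\eta,Y_1]|\le2\sigma j^2+\frac23|Y_1|^2$. By \eqref{eta}, the integral of $|P[\eta,Y_1]|$ over $r\ge R$ is $O(R^{-1}\|Y\|_*)$. Also by \eqref{eta}, $\eta_1=\eta+X$ satisfies $\|\eta_1\|_{H^1}\les\|Y\|_*$. Hence
$$\int P[\eta,X_s]=\int\Big(\tfrac12P_s[X,X]-P_s[\eta_1,X]-P[\partial_s\eta_1,X]\Big)=O(K^{-\frac38}\|Y\|_*^2).$$

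{\it Step 4. Conclusion.} By \eqref{grad} and \eqref{eta}, $|I_4|\le C_K\|Y\|_*\|r^{-1}e\|_{H^1}$. Altogether
$$\frac d{dt}\cL\ge\Big(\frac13-CK^{-\frac38}\Big)\|Y\|_*^2-C_K\big(R^{-1}+\|r^{-1}e\|_{H^1}\big)\|Y\|_*.$$
Fix $K$ large and integrate in time.
\end{proof}

\begin{cor}\label{dissip}
There is $\gamma_M>0$ with the following property. Suppose that $q\le1+\ve$ for $r\le R$ and $t\in I$, where $\ve\le\ve_0$, and that $\|h\|_{C^1(\{q\le1+\ve\})}\le\gamma_M$. Then
$$\int_I\big(\|Y\|_{H^{-1}}^2+\|r^{-1}e\|_{H^1}^2\big)dt\les1+R^{-2}|I|.$$
\end{cor}

\begin{proof}
The function $e$ is supported where $q\ge1$. So Lemma \ref{dist} gives $\|r^{-1}e\|_{H^1}\les\gamma_M\|Y\|_{H^{-1}}+R^{-1}$ for almost every $t$. The integrals in Proposition \ref{virial} are finite by \eqref{nonlin}, and the term containing $\gamma_M$ can be absorbed.
\end{proof}

\section{Profile decomposition}\label{sec-prof}

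\begin{prop}\label{profile}
Let $u$ be a maximal solution with bound $M$ on $[0,T_+)$. Suppose that, for some $t_0<T_+$,
\begin{equation}\label{finite}
\int_{t_0}^{T_+}\big(\|Y\|_{H^{-1}}^2+\|r^{-1}e\|_{H^1}^2\big)dt<\infty.
\end{equation}
Then \eqref{resol} holds, with $u_{rad}$ as in Theorem \ref{mainthm} and $\lambda_1\ll\dots\ll\lambda_J$. If $T_+<\infty$, then $J\ge1$ and $\lambda_J\to0$.
\end{prop}

\begin{proof}
We compare $\cE(w)$ with the free flow in dimension five, which has better smoothing at the origin. Let $U(t)$ be the group of the equation $ir^2\psi_t=(A+2)\psi$. It is unitary on $H^1$ for the scalar product $\la(A+2)\cdot,\cdot\ra$. The function $r^{-3/2}\psi$ is a radial free solution on $\R^5$. So Lemma \ref{kato} and Hardy's inequality on $\R^5$ give
$$\int_\R\|r^{-1}\psi\|_{H^1}^2dt\les\|\psi(0)\|_{H^1}^2.$$
For Schwartz data on $\R^5$, \eqref{w-eq} yields
$$\frac d{dt}\la\cE(w),\psi\ra=\la iY,(2+F')r^{-1}\psi\ra+\la ir^{-1}e,r^{-1}(A-F')\psi\ra.$$
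This computation is justified by Lemma \ref{reg}. The right side is at most $C(\|Y\|_{H^{-1}}+\|r^{-1}e\|_{H^1})\|r^{-1}\psi\|_{H^1}$. By \eqref{finite} and duality, $U(-t)(A+2)^{-1}\cE(w(t))$ is Cauchy in $H^1$. Thus there is $\psi_+\in H^1$ with
\begin{equation}\label{scat}
\cE(w(t))-(A+2)U(t)\psi_+\to0\quad\text{in }H^{-1}\text{ as }t\to T_+.
\end{equation}

Suppose that $T_+=\infty$. For radial data on $\R^n$ with $\widehat\varphi\in C_c^\infty(\R^n\setminus\{0\})$,
$$e^{it\Delta}\varphi=(2it)^{-\frac n2}e^{i|x|^2/4t}\widehat\varphi(x/2t)+o(1)\quad\text{in }\h(\R^n).$$
After multiplication by $r^{(n-2)/2}$, the main term is $t^{-1}e^{ir^2/4t}a(r/t)$ with an arbitrary $a\in C_c^\infty(0,\infty)$. This form is the same for $n=3$ and $n=5$, and it tends to zero in $L^2(ds)$. By density and unitarity there is $\varphi_+\in\hr$ such that $w_L=r^{1/2}e^{it\Delta}\varphi_+$ satisfies
$$\|U(t)\psi_+-w_L(t)\|_{H^1}+\|w_L(t)\|_{L^2}\to0.$$
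Put $y=w-w_L$. Then $F(w)-F(y)\to0$ in $L^2$, and \eqref{scat} gives $\cE(y(t))\to0$ in $H^{-1}$.

Suppose that $T_+<\infty$. By \eqref{holder}, $w(t)$ has a weak limit $w_+=r^{1/2}\varphi_+$, and $y=w-w_+$ satisfies
\begin{equation}\label{y-small}
|y|\les r^{-\frac12}(T_+-t)^{\frac14}.
\end{equation}
By \eqref{scat}, $\cE(w(t))$ converges strongly, necessarily to $\cE(w_+)$. Also $|F(w)-F(w_+)-F(y)|\les\min(|y|,|w_+|)$, which tends to zero in $L^2$. So again $\cE(y(t))\to0$ in $H^{-1}$.

In both cases Lemma \ref{ps} applies to $y(t_n)$ for every $t_n\to T_+$. The continuous function $\la Ay,y\ra/\la AW,W\ra$ therefore approaches the set of integers, and so converges to an integer $J$. It follows that
$$\inf_{\theta_j,s_j}\Big(\Big\|y(t)-\sum_{j=1}^Je^{i\theta_j}W(\cdot-s_j)\Big\|_{H^1}+\sum_{j<J}e^{s_j-s_{j+1}}\Big)\to0.$$
This is \eqref{resol} with $\lambda_j=e^{s_j}$. If $T_+<\infty$, then $J=0$ would allow us to continue $u$ by Proposition \ref{lwp}, and $\lambda_J\to0$ follows from \eqref{y-small}.
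\end{proof}

\section{Nonradiative solutions}\label{sec-non}

It remains to keep the amplitude below $1+\ve$ near $T_+$. Let $\cH(h)$ be the closure of the translates $h(\cdot+a,\cdot)$ under locally uniform convergence. By the Arzel\`a--Ascoli theorem it is compact for this convergence and contained in $\cU$.

\subsection{Existence and compactness}

A {\it free wave} is a function
$$\psi(t,r)=\int_0^\infty e^{-i\xi^2t}\sin(\xi r)a(\xi)\,d\xi,\qquad a\in C_c^\infty(0,\infty).$$
For a weak solution, $\frac d{dt}\int v\bar\psi\,dr=i\int\cN\bar\psi\,dr$. We claim that
\begin{equation}\label{tail}
\Big|\int\cN\bar\psi\,dr\Big|\le C_\psi(1+|t|)^{-2},
\end{equation}
and that this holds uniformly if a smooth cutoff to $r\les R$ is inserted. We may assume $|t|\ge1$. In a region $r\le c|t|$ we have $|\psi|\les r|t|^{-10}$ and $|\cN|\les r^{-3/2}$. In the remaining region we integrate by parts, using $\psi=\Psi_r$ with $|\Psi|\les|t|^{-1/2}$ and
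$$\int_\rho^\infty(|\cN_r|+r^{-1}|\cN|)\,dr\les\rho^{-\frac32}.$$
This proves \eqref{tail}. The following notion is a form of the two-sided Duhamel formula used in \cite{tao2}.

\begin{defn}
A weak solution $V$ on $\R$ is nonradiative if $\int V(t)\overline{\psi(t)}\,dr\to0$ as $t\to\pm\infty$ for every free wave $\psi$.
\end{defn}

By \eqref{tail} this convergence is uniform among solutions with bound $M$. Together with \eqref{holder} this gives the following {\it compactness property}. Let $h_n\to h$ in $\cU$, and let $V_n$ be nonradiative with bound $M$ for elements of $\cH(h_n)$. Then a subsequence converges locally uniformly to a nonradiative solution with bound $M$ for an element of $\cH(h)$.

\begin{lem}\label{limit}
Let $u$ have bound $M$ on $[0,T_+)$. Let $t_n\to T_+$ and $q(t_n,r_n)\ge c>0$, where $r_n\to0$ if $T_+<\infty$. Then $a_n=t_n/r_n^2$ and $b_n=(T_+-t_n)/r_n^2$ tend to infinity. A subsequence of
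$$v_n(t,r)=r_n^{-\frac12}v(t_n+r_n^2t,r_nr)$$
converges locally uniformly to a nonradiative solution for an element of $\cH(h)$.
\end{lem}

\begin{proof}
If $a_n$ has a bounded subsequence, then $r_n\to\infty$ and $v_n(-a_n)\to0$ locally uniformly along it. If $b_n$ has a bounded subsequence, then $T_+<\infty$, and $v_n(b_n)$, a rescaling of the weak limit $v(T_+)$, tends to zero locally uniformly. In either case \eqref{holder} produces a nonzero weak solution $V$ on a closed half-line which vanishes at the endpoint. For a cutoff $\chi$ equal to one on $[0,1]$,
$$\Big|\frac d{dt}\int\chi(r/R)|V|^2dr\Big|\les\Big(\int_R^\infty|V_r|^2dr\Big)^{\frac12}.$$
Integrating in time and letting $R\to\infty$ gives $V=0$, a contradiction.

So a subsequence converges to a weak solution $V$ on $\R$. In view of \eqref{tail}, it suffices to show that the limits of $\int v_n\bar\psi\,dr$ at the two ends of $(-a_n,b_n)$ tend to zero as $n\to\infty$. Each of them is the pairing of $\psi(-a_n)$ or $\psi(b_n)$ with a rescaling of a fixed finite energy function. This function comes from $u(0)$, from $u(T_+)$, or from a weak limit point of $e^{-it\Delta}u(t)$. By density we may assume that its sine transform is in $C_c^\infty(0,\infty)$. The pairing then vanishes for large $|\log r_n|$ because the frequency supports are disjoint. For bounded $|\log r_n|$ it tends to zero by dispersion.
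\end{proof}

\subsection{Regularity}

From now on Fourier multipliers act in time, and $\tau$ is the symbol of $i\partial_t$. Let $P_N$ be smooth dyadic projections to $|\tau|\sim N$, and write $\ell=N^{-1/2}$. The letter $V$ denotes a nonradiative solution, and $q$ and $\cN$ refer to it. By \eqref{holder}, $|P_N\cN|\les r^{-2}\min(r,\ell)^{1/2}$. So the integrals in the next lemma converge absolutely.

\begin{lem}\label{kernel}
$(i)$ For $a\in C_c^\infty(0,\infty)$,
\begin{equation}\label{orth}
\int_0^\infty a(i\partial_t)\sin\big(r\sqrt{i\partial_t}\big)\,\cN(\cdot,r)\,dr=0.
\end{equation}
$(ii)$ We have $P_NV(\cdot,r)=\int_0^\infty\mathcal K_{N,r,r'}*P_N\cN(\cdot,r')\,dr'$, where, for every $\nu\ge0$,
\begin{equation}\label{k-bound}
\int|\mathcal K_{N,r,r'}(t)|\Big(1+\frac{|t|}{\ell^2+\ell r'}\Big)^\nu dt\le C_\nu\min(r',\ell)\Big(1+\frac{r'}\ell\Big)^{\frac12}.
\end{equation}
If $r'\le r/2$, the right side can be multiplied by $e^{-cr/\ell}$.
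\end{lem}

\begin{proof}
Let $\psi$ be a free wave, and let $\chi(t)$ be smooth and constant near $\pm\infty$. Since $V$ is nonradiative, \eqref{v-eq} can be tested against $\chi\bar\psi$ without boundary terms. By the cutoff version of \eqref{tail}, we may integrate in $t$ first and remove the cutoff in $r$ afterwards. The choice $\chi=1$ gives $(i)$.

Let $\xi=\sqrt\tau$ with $\im\xi\ge0$, and let
$$G(\tau)=\xi^{-1}\sin(\xi\min(r,r'))\,e^{i\xi\max(r,r')}$$
be the Dirichlet Green function of $-\partial_r^2-\tau$. Fix $r$, and let $\kappa(t,r')$ be the kernel of $G(i\partial_t)P_N$. For $r'>r$, the part of $\kappa$ with $\tau>0$ is a superposition of the functions $e^{-i\xi^2t+i\xi r'}$. Let $\psi$ be the free wave obtained by replacing $e^{i\xi r'}$ with $2i\sin(\xi r')$ in this superposition. Take $\chi=0$ near $-\infty$ and $\chi=1$ near $+\infty$. By nonstationary phase, $\kappa-\chi\psi$ decreases rapidly in $(t,r')$. So \eqref{v-eq} can be tested against $\kappa(t_0-t,r')$, which gives
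$$P_NV(\cdot,r)=\int_0^\infty G(i\partial_t)P_N\cN(\cdot,r')\,dr'.$$

If $r\ge\ell$, we use $(i)$ to subtract $\xi^{-1}e^{i\xi r}\sin(\xi r')$ from $G$ for $\tau>0$. This leaves $1_{r'>r}\,\xi^{-1}\sin(\xi(r-r'))$. For $\tau<0$ we have $G=\frac12\int_{|r-r'|}^{r+r'}e^{-|\xi|y}dy$. In all cases the resulting symbol satisfies
$$|(N\partial_\tau)^jG|\les\min(r',\ell)(1+r'/\ell)^j\qquad\text{for }|\tau|\sim N,$$
with the factor $e^{-cr/\ell}$ if $r'\le r/2$. Multiply it by a cutoff equal to one on the support of $P_N$. The Cauchy--Schwarz inequality and Plancherel's theorem then give \eqref{k-bound}.
\end{proof}

We recall the composition estimate \cite[Theorems A.5 and A.8]{hor}. On a fixed interval, if $\|g\|_{L^\infty}\le M$, then
\begin{equation}\label{comp}
\|G(g)\|_{C^a}\les\|G\|_{C^{\max(a,1)}(\{|z|\le M\})}(1+\|g\|_{C^a}).
\end{equation}
Put $\|g\|_{a,r}=\|g(r^2\,\cdot)\|_{C^a(\R)}$.

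\begin{lem}\label{smooth}
Let $a>0$. Suppose that $\|\cN(\cdot,r)\|_{a,r}\le\Lambda(s)r^{-3/2}$, where $\int_s^{s+1}\Lambda\le C_0$ for all $s$. Then $\|V(\cdot,r)\|_{a',r}\les(1+C_0)r^{1/2}$ for every noninteger $0<a'\le a+\frac14$.
\end{lem}

\begin{proof}
By scaling we take $r=1$. For $\ell\le1$, Lemma \ref{kernel} gives
$$|P_NV(\cdot,1)|\les e^{-c/\ell}+\int_{1/2}^\infty(\ell r')^{\frac12}\Big(\frac\ell{r'}\Big)^{2a}(r')^{-\frac32}\Lambda(\log r')\,dr'\les(1+C_0)N^{-a-\frac14}.\qedhere$$
\end{proof}

Starting from \eqref{holder} and using \eqref{comp}, we reach the exponents $\frac12,\frac34,\frac78,\frac98$ in turn. So $V_t$ is continuous and bounded on $\R\times[r_1,r_2]$ whenever $0<r_1<r_2$. By the equation, so are $V_r$ and $V_{rr}$. At the origin $V$ may have singular times, but they are nowhere dense.

\begin{lem}\label{origin}
There is a dense set of times near each of which $q^\sigma\le Cr^{2/3}$ for all $r>0$, with $C$ locally uniform.
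\end{lem}

\begin{proof}
The lower semicontinuous function $t\mapsto\int|V_r|^2dr$ has a dense set of continuity points. At such a point $V$ is continuous in the energy norm. Given $\ve>0$, \eqref{amp} then provides $\delta>0$ such that, for all $t_0$ near this point,
$$q(t,r)\le\ve\qquad\text{if }r\le\delta,\ |t-t_0|\le\delta^2.$$
Let $\theta=\frac1{3\sigma}<\frac12$ and $\rho_0>0$, and put $\varpi(t,\rho)=(\rho_0+\rho+|t-t_0|^{1/2})^\theta$. Let $\Theta$ be the least constant such that, everywhere,
\begin{equation}\label{Theta}
|V(t,r)|\le\Theta r^{\frac12}\varpi(t,r),\qquad|V(t+t',r)-V(t,r)|\le\Theta|t'|^{\frac14}\varpi(t,|t'|^{\frac12}).
\end{equation}
It is finite by \eqref{holder}. With $B=\ve^\sigma\Theta+\delta^{-\theta}$ we have
$$|\cN(t,r)|\les Br^{-\frac32}\varpi(t,r),\qquad|\cN(t+t',r)-\cN(t,r)|\les Br^{-2}|t'|^{\frac14}\varpi(t,r+|t'|^{\frac12}).$$
Indeed, either all points involved lie where $q\le\ve$, or the weight is at least $\delta^\theta$ and \eqref{holder} applies. It follows that $|P_N\cN(t,r')|\les B(r')^{-2}\min(r',\ell)^{1/2}\varpi(t,r'+\ell)$. By \eqref{k-bound},
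\begin{equation}\label{PN}
|P_NV(t,r)|\les B\varpi(t,\ell)\int_0^\infty\min(r',\ell)^{\frac32}\Big(1+\frac{r'}\ell\Big)^{\frac12+\theta}\frac{dr'}{(r')^2}\les B\ell^{\frac12}\varpi(t,\ell).
\end{equation}
The same bound holds for $N^{-1}\partial_tP_NV$. Summing in $N$ gives the second inequality in \eqref{Theta} with $CB$ in place of $\Theta$.

For the first one, fix $r$ and let $\widetilde V=P_{\le r^{-2}}V$. For $r'\le2r$, \eqref{PN} and the equation give
$$|(V-\widetilde V)(t,r')|\les Br^{\frac12}\varpi(t,r),\qquad|\widetilde V_{rr}(t,r')|\les B(r')^{-\frac32}\varpi(t,r).$$
As $\widetilde V(t,0)=0$, we have $|2\widetilde V(t,r)-\widetilde V(t,2r)|\le\int_0^{2r}r'|\widetilde V_{rr}|\,dr'$. Therefore
$$\Big|\frac{V(t,r)}r-\frac{V(t,2r)}{2r}\Big|\les Br^{-\frac12}\varpi(t,r).$$
Summing over $r,2r,4r,\dots$ gives $|V|\les Br^{1/2}\varpi(t,r)$.

We have shown $\Theta\le C(\ve^\sigma\Theta+\delta^{-\theta})$. For small $\ve$ this bounds $\Theta$ independently of $\rho_0$ and $t_0$. Letting $\rho_0\to0$ gives $q(t_0,r)\le Cr^{2\theta}$.
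\end{proof}

\section{Rigidity theorem}\label{sec-rig}

\begin{prop}[Rigidity]\label{rigid}
There is a residual set $\mathcal G\subset\cU$ such that, for $h\in\mathcal G$, every nonradiative solution for an element of $\cH(h)$ satisfies $q\le1$ everywhere.
\end{prop}

For rational $0<\delta<d/2$ and $M\in\mathbb N$, let $\mathcal B(\delta,M)$ be the set of $h\in\cU$ for which some element of $\cH(h)$ admits a nonradiative solution with bound $M$ such that
\begin{align}
&q^\sigma\le Mr^{2/3}&&\text{for }|t|\le3\delta,\ r>0,\label{c1}\\
&1+\delta\le q\le1+d-\delta&&\text{for }|t|\le\delta,\ |s|\le\delta,\label{c2}\\
&\max_{|t|\le\delta}q-\min_{|t|\le\delta}q\ge1/M&&\text{for }|s|\le\delta.\label{c3}
\end{align}
By the compactness property, $\mathcal B(\delta,M)$ is closed in $\cU$.

\begin{lem}\label{nowhere}
The set $\mathcal B(\delta,M)$ has empty interior.
\end{lem}

\begin{proof}
Fix $h_0\in\cU$ with all derivatives bounded. Such functions are dense, as one sees by compressing the layer and mollifying. It suffices to find smooth $h\notin\mathcal B(\delta,M)$ arbitrarily close to $h_0$ in $C^k$, for finite $k$ as in \eqref{k-con}. Put
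$$\alpha=k+\tfrac{11}{10},\qquad\beta=\alpha+\tfrac15,$$
and fix $\kappa>0$ with $(1+\kappa)(k+1)<\alpha$. By \eqref{k-con}, $F$ is locally $C^\beta$.

Let $0\le\chi\in C_c^\infty(-1,1)$ have integral one. Let $\chi_1\in C_c^\infty(1,1+d)$ equal one on $[1+\delta,1+d-\delta]$. We take $h=h_0+\sum_{j\in\mathbb Z}h^{(j)}$, where the {\it spikes} are
$$h^{(j)}(s,q)=c\,N_j^{1+\kappa-\alpha}\chi\big(N_j^{1+\kappa}(s-j\delta)\big)\chi_1(q)\cos(N_je^{\Gamma q}),\qquad N_j=N_*^{1+(j\bmod L)}.$$
The large parameters $\Gamma$, $L\in\mathbb N$, and $N_*$ will be chosen in this order. The constant $c=c(\Gamma)>0$ is so small that the map $z\mapsto c\chi_1(|z|^2)\cos(Ne^{\Gamma|z|^2})z$ has $C^a$ norm at most $N^a$ for $1\le a\le\beta$ and $N\ge1$. Then $h\to h_0$ in $C^k$ as $N_*\to\infty$.

Suppose that $h\in\mathcal B(\delta,M)$, and let $V$ be a corresponding solution. The sum of the spikes is periodic in $s$. So the relevant element of $\cH(h)$ is the sum of some $\tilde h_0\in\cH(h_0)$ and a translate of the spikes, with centers $s_j=\log r_j$. Accordingly we write $\cN=\cN^0+\sum_j\cN_j$, where $\cN^0=r^{-2}(q^\sigma+\tilde h_0)V$. We shall show that one $\cN_j$ dominates all other terms in \eqref{orth}. Constants may depend on $h_0,k,\delta,M$, but never on $L$, $N_*$, or $V$.

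{\it Step 1. Regularity away from the origin.} Suppose that $\|V\|_{a,r}\les r^{1/2}$ for some $a\le\alpha$. By \eqref{comp}, the hypothesis of Lemma \ref{smooth} holds with
$$\Lambda(s)=C\Big(1+\sum_jN_j^{1+\kappa}\chi\big(N_j^{1+\kappa}(s-s_j)\big)\Big).$$
Its integrals over unit intervals are bounded. Finitely many iterations give
\begin{equation}\label{step1}
\|V(\cdot,r)\|_{\beta,r}\les r^{\frac12},\qquad\|\cN^0(\cdot,r)\|_{\beta,r}\les r^{-\frac32},
\end{equation}
with constants independent of $\Gamma$ as well. In particular $q_t$, $q_{tt}$, and $V_r$ are bounded for $|s|\le1$, uniformly in $\Gamma$.

{\it Step 2. Regularity near the origin.} Fix $r_*<1$ with $Mr_*^{2/3}<1$. By \eqref{c1}, for $r\le r_*$ and $|t|\le3\delta$ we have $q<1$, and so $\cN=r^{-2-\sigma}F(V)$. Let $I$ be an interval with $[-2\delta,2\delta]\subset I\subset[-3\delta,3\delta]$. For $a\le\beta$, \eqref{comp} and the homogeneity of $F$ give
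$$\|\cN(\cdot,r)\|_{C^a(I)}\les r^{-2}\sup_Iq^\sigma\,\|V(\cdot,r)\|_{C^a(I)}\les r^{-\frac43}\|V(\cdot,r)\|_{C^a(I)}.$$
Assume that $\sup_{r\le r_*}\|V(\cdot,r)\|_{C^a(I)}\les1$ for some $a\le\alpha$, which is true for $a=\frac14$. We estimate $P_NV$, $N\ge1$, on a slightly smaller interval by Lemma \ref{kernel}. The sources with $r'\le r_*$, cut off smoothly to $I$, contribute at most
$$C\ell^{2a}\int_0^{r_*}\min(r',\ell)(1+r'/\ell)^{\frac12}(r')^{-\frac43}dr'\les\ell^{2a+\frac12}.$$
The remaining sources with $r'\le r_*$ contribute $O(\ell^\nu)$ for every $\nu$, by \eqref{k-bound}. Those with $r'\ge r_*$ contribute $O(\ell^{2a+1/2})$, by Step 1. So we can increase $a$ by up to $\frac14$, through noninteger values, at the cost of shrinking $I$. After finitely many steps,
\begin{equation}\label{step2}
\|\cN(\cdot,r)\|_{C^\beta([-2\delta,2\delta])}\les r^{-\frac43}\qquad(r\le r_*).
\end{equation}

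{\it Step 3. The test operator.} After relabeling, the spike of index $0$ has center $|s_0|\le\delta/2$. Write $N=N_0$ for its frequency. By \eqref{c3} and the bound on $q_{tt}$, there is an interval $I_0\subset[-\delta,\delta]$ of length $c_1$ on which $|q_t(t,r_0)|\ge c_1$. Here $c_1>0$ is independent of $\Gamma$. Let $\phi(t)=e^{\Gamma q(t,r_0)}$. We fix $\Gamma$ so large that, on $I_0$,
$$\phi''=\Gamma\phi\,(\Gamma q_t^2+q_{tt})\ge1.$$
From now on constants may depend on $\Gamma$. On $I_0$ we have $c_2\le|\phi'|\le C_2$ with $c_2>0$. Choose $\rho\in C_c^\infty(0,\infty)$ equal to one on $[c_2/2,2C_2]$. Let $\zeta\in C_c^\infty(I_0)$ be a translate of a fixed nonzero bump. With
$$S_r=\rho(i\partial_t/N)\sin\big(r\sqrt{i\partial_t}\big),$$
identity \eqref{orth} gives
\begin{equation}\label{zero}
\int_0^\infty\zeta S_r\cN(\cdot,r)\,dr=0.
\end{equation}

If the symbol of a multiplier $S$ is bounded by $B$ and its derivative by $B'$, then
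\begin{equation}\label{mult}
\|\zeta Sg\|_{L^2_t}\les(B+B')\|g\|_{L^\infty_t},\qquad\|\zeta Sg-S(\zeta g)\|_{L^2_t}\les B'\|g\|_{L^\infty_t}.
\end{equation}
To see this, write $g=(t+i)g_1$ with $g_1\in L^2_t$, and note that the commutators of $S$ with $t$ and with $(t+i)\zeta$ have norm $O(B')$ on $L^2_t$. For $S_r$ we have $B\les\min(1,\sqrt Nr)$ and $B'\les r/\sqrt N$. Since $S_r$ is localized at frequency $N$, it follows that
\begin{equation}\label{Sr}
\|\zeta S_rg\|_{L^2_t}\les\min(1,\sqrt Nr)(1+r)\,(N\varrho^2)^{-a}\|g\|_{a,\varrho}\qquad(a,\varrho>0).
\end{equation}

{\it Step 4. The main term.} Let $g_r=r^{-1}\chi_1(q)\cos(Ne^{\Gamma q})V$, evaluated at radius $r$. Then
$$\cN_0\,dr=cN^{-\alpha}g_r\,N^{1+\kappa}\chi\big(N^{1+\kappa}(s-s_0)\big)\,ds.$$
On the support of the spike, $\|g_r-g_{r_0}\|_{L^\infty_t}\les N^{-\kappa}$. Moreover the symbol of $S_r-S_{r_0}$ and its derivative are $O(N^{-1/2})$ there. By \eqref{mult},
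$$\int\zeta S_r\cN_0\,dr=cN^{-\alpha}\big(S_{r_0}(\zeta g_{r_0})+o(1)\big)\quad\text{in }L^2_t,$$
uniformly as $N_*\to\infty$.

By \eqref{c2}, $\zeta g_{r_0}=a_0(t)\cos(N\phi)$ with $a_0=r_0^{-1}\zeta V(\cdot,r_0)$. This amplitude is bounded in $C^1$, and $\|a_0\|_{L^2_t}\gtrsim1$. Let $\Sigma=[c_2N/2,2C_2N]$. One integration by parts shows that one of the functions $a_0e^{\pm iN\phi}$ has Fourier transform $O((N+|\tau|)^{-1})$ outside $\Sigma$, and that the other obeys this bound on $\Sigma$. Therefore
$$\int_\Sigma|\widehat{\zeta g_{r_0}}|^2d\tau\gtrsim1.$$
Since $\phi''\ge1$, van der Corput's lemma gives $|\widehat{\zeta g_{r_0}}|^2\les N^{-1}$. The subset of $\Sigma$ where $|\sin(r_0\sqrt\tau)|\le\ve$ has measure $O(\ve N)$, so it carries only $O(\ve)$ of the last integral. Fixing $\ve$ small, we conclude that, for large $N_*$,
\begin{equation}\label{lower}
\Big\|\int\zeta S_r\cN_0\,dr\Big\|_{L^2_t}\ge c_3N^{-\alpha},
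\end{equation}
where $c_3>0$ is independent of $L$ and $N_*$. By \eqref{c1} and \eqref{c2}, this spike lies in $r>r_*$.

{\it Step 5. The other terms.} For $r\le r_*$, split $\cN$ by a time cutoff which is supported in $(-2\delta,2\delta)$ and equals one on $[-\frac32\delta,\frac32\delta]$. By \eqref{step2} and \eqref{Sr} with $\varrho=1$, the inner part contributes to \eqref{zero} at most
$$CN^{-\beta}\int_0^{r_*}\min(1,\sqrt Nr)\,r^{-\frac43}dr\les N^{\frac16-\beta}=N^{-\alpha-\frac1{30}}.$$
The outer part contributes $O(N^{-\beta})$, because $|\cN|\les r^{-3/2}$ and the kernel of $S_r$ is $O(N^{3/2}r(\sqrt N|t|)^{-\nu})$ for every $\nu$.

For $r\ge r_*$ we use \eqref{Sr} with $\varrho=r$. By \eqref{step1}, $\cN^0$ contributes $O(N^{-\beta})$. By \eqref{comp}, a spike with $j\ne0$ and $r_j\ge r_*/2$ contributes at most
$$C(1+r_j)r_j^{-\frac12}N_j^{-\alpha}\Big(\frac{N_j}{Nr_j^2}\Big)^a,\qquad a\in\{1,\beta\}.$$
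Take $a=1$ if $N_j\ge N$, and $a=\beta$ otherwise. The bound is then at most
$$CN^{-\alpha}r_j^{-\frac32}\min(N_j/N,N/N_j)^{\frac15}.$$
The terms with $N_j\ne N$ sum to $O(N_*^{-1/5}N^{-\alpha})$. If $N_j=N$, then $|s_j-s_0|\ge L\delta$. For large $L$ this forces $s_j\ge s_0+L\delta$, and these terms sum to $O(e^{-L\delta}N^{-\alpha})$.

Comparing with \eqref{zero} and \eqref{lower}, we obtain
$$c_3\les e^{-L\delta}+N_*^{-\frac1{30}}.$$
This is false when $L$ and then $N_*$ are large. Hence $h\notin\mathcal B(\delta,M)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Let $\mathcal G$ be the complement in $\cU$ of the countably many sets $\mathcal B(\delta,M)$. Let $h\in\mathcal G$, and let $V$ be nonradiative for an element of $\cH(h)$. We claim that $q_t=0$ on the open set $O=\{1<q<1+d\}$. Otherwise, by continuity, $q_t\ne0$ at a point of $O$ whose time is as in Lemma \ref{origin}. Move this point to $t=s=0$ by a time translation and a scaling. Then \eqref{c1}--\eqref{c3} hold for small $\delta$ and large $M$, contrary to $h\in\mathcal G$.

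Suppose that $q>1$ somewhere. Since $q\to0$ as $r\to0$, the set $O$ contains $\{t_0\}\times\mathcal I$ for some interval $\mathcal I$. For $r\in\mathcal I$, the set of times with $q(t,r)=q(t_0,r)$ is open and closed. So $q$ is independent of time and greater than one on $\R\times\mathcal I$. This contradicts Lemmas \ref{standing} and \ref{noex} in the Appendix.
\end{proof}

\section{Soliton resolution: Proof of Theorem \ref{mainthm}}

Let $\mathcal O_M$ be the set of $h\in\cU$ for which there is $0<\ve<\ve_0$ such that
\begin{enumerate}
\item[$(a)$] $\|h\|_{C^1(\{q\le1+\ve\})}<\gamma_M$,
\item[$(b)$] every nonradiative solution with bound $M$ for an element of $\cH(h)$ satisfies $q<1+\ve$ everywhere.
\end{enumerate}
For fixed $\ve$ both conditions are open. For $(b)$, move a point with $q\ge1+\ve$ to $(t,r)=(0,1)$ and use the compactness property. Condition $(a)$ holds for small $\ve$, because $h$ and its first derivatives are uniformly continuous and vanish for $q\le1$. So $\mathcal G\subset\mathcal O_M$ by Proposition \ref{rigid}, and $\mathcal O_M$ is dense by Baire's theorem.

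Let $h\in\mathcal O_M$, and let $u$ be as in the theorem. By Lemma \ref{limit} and $(b)$ there are $t_0<T_+$ and $R>0$ such that
$$q(t,r)\le1+\ve\qquad\text{for }t_0\le t<T_+,\ r\le R,$$
with $R=\infty$ if $T_+=\infty$. Corollary \ref{dissip} gives \eqref{finite}, and Proposition \ref{profile} gives \eqref{resol}.

Finally, if $J\ge1$, then $q(t,\lambda_J(t))\to W(0)^2>0$. Apply Lemma \ref{limit} to any sequence $t_n\to T_+$ with $r_n=\lambda_J(t_n)$. It shows that $\lambda_J\ll\sqrt t$ if $T_+=\infty$, and that $\lambda_J\ll\sqrt{T_+-t}$ if $T_+<\infty$. \qed

\section{Appendix}

Here we exclude nonradiative solutions whose amplitude is frozen inside the layer.

\begin{lem}\label{standing}
Let $V$ be nonradiative. If $\rho=|V|^2$ is positive and independent of time on $\R\times\mathcal I$ for an open interval $\mathcal I$, then $V=e^{i\omega t}\phi(r)$ everywhere, for some $\omega\in\R$.
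\end{lem}

\begin{proof}
Write $V=\sqrt\rho\,e^{i\vartheta}$ on $\R\times\mathcal I$. Since $\rho_t=0$, the current $\mathcal J=\rho\vartheta_r$ depends only on $t$. The equation gives
$$\vartheta_t=\frac{(\sqrt\rho)''}{\sqrt\rho}+r^{-2}f-\frac{\mathcal J^2}{\rho^2}.$$
For $r_1<r_2$ in $\mathcal I$ we have $\vartheta(t,r_2)-\vartheta(t,r_1)=\mathcal J\int_{r_1}^{r_2}\rho^{-1}dr$. Hence $\mathcal J'=a_1+a_2\mathcal J^2$ with constants $a_1,a_2$, and so $\mathcal J$ is monotone. Its primitive is bounded, being a multiple of the change of a localized mass. Therefore $\mathcal J=0$, and $V=e^{i\omega t}\phi(r)$ on $\R\times\mathcal I$.

For fixed $t'$, the function $z=(1+t^2)^{-1/2}(V(t+t')-e^{i\omega t'}V(t))$ vanishes on $\R\times\mathcal I$ and satisfies $|iz_t+z_{rr}|\les(1+r^{-2})|z|$. We use the standard Carleman argument. Let $\Phi=(r-r_0)^2$ and $\mu>0$. The symmetric and antisymmetric parts of $e^{\mu\Phi}(i\partial_t+\partial_r^2)e^{-\mu\Phi}$ have commutator $-8\mu\partial_r^2+32\mu^3\Phi$. So, for $g$ compactly supported in $r$,
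$$\mu^{\frac32}\|(r-r_0)e^{\mu\Phi}g\|_{L^2_{t,r}}\les\|e^{\mu\Phi}(i\partial_t+\partial_r^2)g\|_{L^2_{t,r}}.$$
Apply this with large $r_0$ to the part of $z$ to the right of $\mathcal I$, cut off in $r_0-2\le r\le r_0-1$. Apply it with $r_0=0$ to the part to the left of $\mathcal I$, cut off near $r=0$. In each case the weight is smallest where the cutoff varies. Letting $\mu\to\infty$ and then removing the cutoffs gives $z=0$.
\end{proof}

\begin{lem}\label{noex}
Let $h\in\cU$. Every weak solution of the form $e^{i\omega t}\phi(r)$ satisfies $q<1$ everywhere.
\end{lem}

\begin{proof}
We have $\phi''=(\omega-r^{-2}f)\phi$ with $f$ bounded. If $\omega<0$, a nonzero $\phi$ is asymptotic to a nonzero sinusoid, which contradicts $\phi'\in L^2(dr)$. If $\omega>0$, then $\phi$ and $\phi'$ decay exponentially.

So let $\omega\ge0$, put $y=r^{-1/2}\phi$, and consider the Pohozaev function
$$G=|y_s|^2-\big(\tfrac14+\omega r^2\big)q+\mathcal F(s,q),\qquad\frac{dG}{ds}=-2\omega r^2q+(\partial_s\mathcal F)(s,q).$$
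It vanishes at $s=\pm\infty$, and $G'\le0$ where $q\le1$. At a point where $q\ge1$ and $G\le\frac1{24}$,
$$\omega r^2q\ge\frac{q^{\sigma+1}}{\sigma+1}-\frac q4-\frac1{50}-\frac1{24}\ge\frac1{12}-\frac1{50}-\frac1{24}>\frac1{50},$$
and hence $G'<0$. Starting from $s=-\infty$, we see that $G$ is nonincreasing on $\R$, with $G'<0$ wherever $q\ge1$. Since $G(\pm\infty)=0$, there is no such point.
\end{proof}

\end{document}
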